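\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ass}{Ass}
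\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\title[Heights of associated primes of local cohomology]{The growth rate of heights of associated primes of local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal of a polynomial ring $R$, generated by $r$ polynomials of degree at most $d$. In positive characteristic, Y.~Zhang proved that the associated primes of the local cohomology modules $H^i_I(R)$ have height at most $rd$, and he left the case of characteristic~0 open. We determine the growth rate of the optimal bound in characteristic~0. It is exponential in $r$ for $d=2$, and it is $2\uparrow^{d-1}(r/2+o(r))$, in Knuth's arrow notation, for each $d \ge 3$. Even for ideals with three generators, no primitive recursive function of the degrees bounds the height.
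\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many invariants of a polynomial ideal can be bounded in terms of the number and the degrees of its generators, with no reference to the number of variables. The best known example is projective dimension, for which this is Stillman's conjecture, proved by Ananyan and Hochster \cite{AH1}. An earlier bound of this kind, due to Y.~Zhang \cite{Zha}, concerns the associated primes of local cohomology in positive characteristic. In this paper, we find out what replaces Zhang's bound in characteristic~0.

\subsection{Local cohomology}

We collect the facts we need about local cohomology in \S\ref{s:back}; a few words suffice for now. Let $R=k[x_1,\ldots,x_n]$ be a polynomial ring over a field and let $I=(f_1,\ldots,f_r)$. The modules $H^i_I(R)$ depend only on the radical of $I$, and they vanish for $i>r$. The basic example is $E_R=H^n_{\fm}(R)$, where $\fm=(x_1,\ldots,x_n)$. This is the injective hull of $R/\fm$, and $\fm$ is its only associated prime.

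The minimal primes of $I$ have height at most $r$, but the modules $H^i_I(R)$ can have associated primes of larger height. For instance, if $k$ has characteristic~0 and $I$ is generated by the three $2 \times 2$ minors of a $2 \times 3$ matrix of variables, then $H^3_I(R) \cong E_R$ \cite[Example~6.1]{Wal}. Here three quadrics produce an associated prime of height~6.

\subsection{The problem}

Using the Frobenius map, Zhang \cite[Theorem~1]{Zha} proved that if $k$ has positive characteristic then
\begin{equation} \label{eq:zhang}
\hgt \fp \le \deg f_1+\cdots+\deg f_r \qquad \text{for all $i$ and all $\fp \in \Ass H^i_I(R)$.}
\end{equation}
He recorded the case of characteristic~0 as an open question. To state the problem quantitatively, let $h(r,d)$ be the supremum of the heights of the associated primes of the modules $H^i_I(R)$. Here $k$ runs over all fields of characteristic~0, the integers $n$ and $i$ are arbitrary, and $I$ runs over the ideals generated by $r$ polynomials of degree at most $d$. The work of Ananyan and Hochster implies that $h(r,d)$ is finite, while \eqref{eq:zhang} would give $h(r,d) \le rd$. The problem is to find the true size of $h(r,d)$.

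The minors above give equality in \eqref{eq:zhang}. The smallest instance of our construction exceeds it by one.

\begin{example} \label{ex:five}
Let $R$ be the polynomial ring over $\bQ$ in the eleven variables $u_1$, $u_2$ and $a_j$, $b_j$, $z_j$ for $1 \le j \le 3$. Let $I$ be generated by the five quadrics
\begin{displaymath}
u_1a_j+u_2b_j \quad (1 \le j \le 3), \qquad a_1z_1+a_2z_2+a_3z_3, \qquad b_1z_1+b_2z_2+b_3z_3.
\end{displaymath}
Then $H^5_I(R) \cong E_R$ by Theorem~\ref{thm:identity}. The associated prime has height~11, and the degrees add up to~10.
\end{example}

\subsection{Main results}

Recall Knuth's notation: $2\uparrow^1 j=2^j$, and $2\uparrow^{e+1} j$ is obtained by applying the function $x \mapsto 2\uparrow^e x$ to the number~1 a total of $j$ times. Thus $2\uparrow^2 j$ is a tower of $j$ twos. We write $\log^* x$ for the least $j \ge 0$ with $2\uparrow^2 j \ge x$. Our main theorem locates $h(r,d)$ in this hierarchy.

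\begin{maintheorem} \label{thmA}
We have the following bounds.
\begin{enumerate}
\item If $r \ge 62$ then $2^{r/24} \le h(r,2) \le 16r \cdot 4^r$.
\item If $d \ge 3$ and $r \ge 86$ then
\begin{displaymath}
2\uparrow^{d-1}\bigl(\lfloor r/2 \rfloor-42\bigr) \;\le\; h(r,d) \;\le\; 2\uparrow^{d-1}\bigl(\lfloor r/2 \rfloor+\log^*(10dr)+1\bigr).
\end{displaymath}
\end{enumerate}
The upper bounds hold for all $r \ge 1$.
\end{maintheorem}

For $d \ge 3$, the two bounds agree both in the number of arrows and in the coefficient $1/2$ of $r$. So for $r$ cubics the optimal bound is a tower of twos of height about $r/2$, whereas in positive characteristic it is at most $3r$. The value of $h(r,d)$ does not change if one allows only homogeneous generators (Lemma~\ref{lem:homog}). We have not tried to optimize the remaining constants.

The lower bounds come from explicit ideals, defined over $\bQ$, with $H^r_I(R) \cong E_R$. At the cost of raising the degree, such examples can be written with only three generators.

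\begin{maintheorem} \label{thmB}
For each $e \ge 2$ there is a polynomial ring $R$ over $\bQ$ in at least $2\uparrow^e 3$ variables, and an ideal $I$ generated by three polynomials of degree at most $2e+14$, such that $H^3_I(R) \cong E_R$.
\end{maintheorem}

The function $e \mapsto 2\uparrow^e 3$ is a version of Ackermann's function, and eventually exceeds any primitive recursive function. Hence \eqref{eq:zhang} remains false in characteristic~0 if its right side is replaced by any primitive recursive function of the sum of the degrees.

Our examples are all built from one identity between top local cohomology modules (Theorem~\ref{thm:identity}). Under suitable conditions, it lets two equations of degree $d$ stand in for a long list of equations of degree $d-1$. That list can in turn set up the conditions needed to use the identity again, with a far longer list. Each such step uses two equations, which accounts for the $r/2$ in the lower bound. The upper bound matches because a single equation cannot perform such a step:

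\begin{maintheorem} \label{thmC}
Let $T \subset R$ be polynomial rings over a field such that $R$ is flat over $T$ and every prime ideal of $T$ extends to a prime ideal of $R$. Let $I=JR+(f)$, where $J$ is an ideal of $T$ and $f$ is any element of $R$. Then every associated prime of $H^i_I(R)$ has height at most $\dim T+1$.
\end{maintheorem}

\subsection{Related work}

Zhang also asked whether the projective dimension of $R/I$ is at most the sum of the degrees of the generators. McCullough \cite{McC} showed that it is not, and larger examples were given in \cite{BMN}. Large projective dimension need not be visible in local cohomology, however: the radicals of McCullough's ideals are generated by variables.

Our upper bound refines the small subalgebra method of Ananyan and Hochster \cite{AH1}, and uses the linear bound on strength due to Kazhdan, Lampert, and Polishchuk \cite{KLP}. The new ingredient is Theorem~\ref{thmC}, which halves the number of iterations in the top degree. Explicit bounds for small subalgebras in all degrees appear in \cite{CLM}. For quadrics, the bound $2^{r+1}(r-2)+4$ of \cite{AH2} already gives an exponential upper bound on $h(r,2)$, with a better base than ours; what is new in Theorem~\ref{thmA}(a) is the lower bound.

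The idea of turning one computation of top local cohomology into an identity valid in every $\bQ$-algebra was used by Huneke, Katz, and Marley \cite{HKM}. They applied it to the $2 \times 3$ minors in order to reduce to ideals with three generators, and we do the same at the end of the proof of Theorem~\ref{thmB}. We prove our identity by comparing local cohomology with singular cohomology, as in \cite{LSW}. Topological computations of this kind were made for determinantal varieties by Bruns and Schw\"anzl \cite{BS}, and for determinantal nullcones in \cite{JPSW}.

\subsection{Notation}

Rings are commutative and Noetherian, and polynomial rings have finitely many variables. The following symbols are used throughout:
\begin{description}[align=right,labelwidth=1.9cm,leftmargin=!]
\item[$\fm$] the ideal generated by the variables of a polynomial ring $R$
\item[$E_R$] the injective hull of $R/\fm$
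\item[$A_e(j)$] the number $2\uparrow^e j$ (\S\ref{ss:ack})
\item[$\Phi^j$] the $j$-fold iterate of a function $\Phi$
\item[{$[f]$}] the top local cohomology module of a list $f$ (\S\ref{ss:lists})
\item[$f \sim g$] the modules $[f]$ and $[g]$ are isomorphic (\S\ref{ss:lists})
\item[$H^j_c$] singular cohomology with compact supports and coefficients in $\bC$
\end{description}

\section{Background} \label{s:back}

In this section, we recall some facts about local cohomology and about the functions $2\uparrow^e j$. A general reference for the former is \cite{ILL}.

\subsection{Local cohomology}

Let $I$ be an ideal of a ring $B$. The modules $H^i_I(B)$ are computed by the \v{C}ech complex on any generating set of $I$. They therefore commute with flat base change, and vanish when $i$ exceeds the number of generators. For $f \in B$ there is a long exact sequence
\begin{equation} \label{eq:les}
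\cdots \to H^i_{I+(f)}(B) \to H^i_I(B) \to H^i_I(B_f) \to H^{i+1}_{I+(f)}(B) \to \cdots.
\end{equation}
For a module $N$, the kernel and cokernel of $N \to N_f$ are $H^0_{(f)}(N)$ and $H^1_{(f)}(N)$. We thus obtain short exact sequences
\begin{equation} \label{eq:ses}
0 \to H^1_{(f)}\bigl(H^{i-1}_I(B)\bigr) \to H^i_{I+(f)}(B) \to H^0_{(f)}\bigl(H^i_I(B)\bigr) \to 0.
\end{equation}

\subsection{Comparison with topology}

The next result is a form of \cite[Theorem~3.1]{LSW}. The case we need has a short proof, which we include.

\begin{proposition} \label{prop:top}
Let $I$ be an ideal of $R=\bQ[x_1,\ldots,x_n]$ generated by $r$ elements, with $2 \le r \le n$, and let $V \subset \bC^n$ be its zero set. Suppose the support of $H^r_I(R)$ is contained in $\{\fm\}$. Then $H^r_I(R) \cong E_R^{\oplus \mu}$, where $\mu=\dim H^{n-r}_c(V)$.
\end{proposition}

\begin{proof}
The Weyl algebra acts on $H^r_I(R)$. By Kashiwara's lemma, a module over the Weyl algebra supported at $\fm$ is a direct sum of copies of $E_R$ (see also \cite[\S 2]{Lyu}). Let $\mu$ be the number of copies, and put $H=\bC \otimes_{\bQ} H^r_I(R)$. The space $E_R/\sum_i \partial_i E_R$ is one dimensional, spanned by $1/(x_1 \cdots x_n)$, and so $H/\sum_i \partial_i H$ has dimension $\mu$.

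Let $U=\bC^n \setminus V$. It is covered by $r$ affine open sets, so $H^q(U,\Omega^p_U)=0$ if $q \ge r$ or $p>n$. Moreover, $H^{r-1}(U,\mathcal{O}_U)=H$, and the sheaves $\Omega^p_U$ are free. The Hodge to de Rham spectral sequence therefore gives
\begin{displaymath}
H^{n+r-1}_{\mathrm{dR}}(U) \cong H \big/ \textstyle\sum_i \partial_i H.
\end{displaymath}
By Grothendieck's comparison theorem \cite{Gro} and Poincar\'e duality, the left side is dual to $H^{n-r+1}_c(U)$. This group is isomorphic to $H^{n-r}_c(V)$, because $H^j_c(\bC^n)=0$ for $j<2n$.
\end{proof}

\subsection{The Ackermann hierarchy} \label{ss:ack}

Put $A_e(j)=2\uparrow^e j$ for $e \ge 1$ and $j \ge 0$. Thus
\begin{displaymath}
A_1(j)=2^j, \qquad A_{e+1}(0)=1, \qquad A_{e+1}(j+1)=A_e(A_{e+1}(j)).
\end{displaymath}
Simple inductions give
\begin{equation} \label{eq:ack}
A_e(1)=2, \qquad A_e(j+1) \ge 2A_e(j), \qquad A_{e+1}(j) \ge A_e(j).
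\end{equation}
In particular, $\log^* x \le \lceil \log_2 x \rceil$ for $x \ge 1$. We will need to know that a constant inside $A_e$ has little effect on the iterates.

\begin{lemma} \label{lem:iterate}
Let $c$ be a positive integer, and let $\Phi$ be a function from the positive integers to themselves with $\Phi(x) \le A_e(cx)$ for all $x$. Then $\Phi^j(x) \le A_{e+1}(j+\log^*(2cx))$ for all $j$ and $x$.
\end{lemma}

\begin{proof}
By \eqref{eq:ack}, we have $2c\,\Phi(x) \le 2^{cx}A_e(cx) \le A_e(2cx)$. Induction on $j$ gives $2c\,\Phi^j(x) \le A_e^j(2cx)$. If $i=\log^*(2cx)$ then $2cx \le A_2(i) \le A_{e+1}(i)$, and so $A_e^j(2cx) \le A_{e+1}(i+j)$.
\end{proof}

\section{An identity for top local cohomology} \label{s:identity}

In this section, we prove the identity on which the lower bounds rest. It comes from the equations stating that three matrices form a complex.

\subsection{Lists} \label{ss:lists}

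A \emph{list} in a ring $B$ is a finite sequence $f=(f_1,\ldots,f_r)$ of elements of $B$. We regard a matrix as the list of its entries, and write $(f,g)$ for the concatenation of two lists. For a list $f$ of length $r$, put
\begin{displaymath}
[f]=H^r_{(f_1,\ldots,f_r)}(B) \cong H^1_{(f_1)}(B) \otimes_B \cdots \otimes_B H^1_{(f_r)}(B).
\end{displaymath}
The isomorphism holds because $[f]$ is the cokernel of the last map in the \v{C}ech complex. For the same reason, $[f]$ commutes with arbitrary base change. We write $f \sim g$ if $[f] \cong [g]$ as $B$-modules; the two lists may have different lengths. We use the following rules without further comment:
\begin{enumerate}
\item If $f$ and $g$ have the same length and generate the same ideal, then $f \sim g$.
\item If $f \sim g$ then $(f,c) \sim (g,c)$ for any list $c$.
\item If $f \sim g$ and $\varphi \colon B \to B'$ is a ring homomorphism, then $\varphi(f) \sim \varphi(g)$.
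\end{enumerate}

\begin{example} \label{ex:minors}
Let $X$ be a $2 \times 3$ matrix over a $\bQ$-algebra, and let $\Delta$ be the list of its three $2 \times 2$ minors. Then $\Delta \sim X$. For a matrix of variables this is the computation \cite[Example~6.1]{Wal} quoted in the introduction, and the general case follows from rule~(c), as in \cite{HKM}.
\end{example}

\subsection{A vanishing result}

Let $u$, $Y$, and $Z$ be matrices over a ring $B$ of sizes $1 \times m$, $m \times t$, and $t \times \ell$. The list $(uY,YZ)$ has length $r=t+m\ell$. Let $I$ be the ideal it generates. The equality
\begin{equation} \label{eq:assoc}
(uY)Z=u(YZ)
\end{equation}
gives $\ell$ relations among the generators. If $u_i$ is a unit, they express the $i$th row of $YZ$ in terms of the other generators, so $I$ is generated by $r-\ell$ elements. If an entry in the $j$th row of $Z$ is a unit, then the $j$th entry of $uY$ is redundant, so $I$ is generated by $r-1$ elements.

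\begin{lemma} \label{lem:vanish}
If $1 \le m \le \ell$ and $m<t$, then $[uY,YZ]=0$.
\end{lemma}

\begin{proof}
Put $I_i=I+(u_1,\ldots,u_i)$ for $0 \le i \le m$. For $i \ge 1$, the ideal $I_{i-1}B_{u_i}$ is generated by $r-\ell+i-1$ elements, and this number is less than $r$. By \eqref{eq:les}, the map $H^r_{I_i}(B) \to H^r_{I_{i-1}}(B)$ is therefore surjective. Hence $H^r_I(B)$ is a quotient of $H^r_{I_m}(B)$. The latter vanishes, since $I_m$ is generated by the list $(u,YZ)$, of length $m+m\ell<r$.
\end{proof}

\subsection{The identity}

We now turn to the first value of $\ell$ not covered by Lemma~\ref{lem:vanish}, namely $\ell=m-1$.

\begin{theorem} \label{thm:identity}
Let $2 \le m<t$, and let $u$, $Y$, and $Z$ be matrices over a $\bQ$-algebra of sizes $1 \times m$, $m \times t$, and $t \times (m-1)$. Then
\begin{displaymath}
(uY,YZ) \sim (u,Y,Z).
\end{displaymath}
\end{theorem}

The proof requires two lemmas about the universal case. Put $\ell=m-1$. Let the entries of $u$, $Y$, and $Z$ be distinct variables, let $R$ be the polynomial ring they generate over $\bQ$, and let $I$ be the ideal generated by $(uY,YZ)$. The number of variables is $n=m+mt+t\ell$, the number of generators is $r=t+m\ell$, and
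\begin{equation} \label{eq:n-r}
n-r=1+2\ell t-\ell^2.
\end{equation}

\begin{lemma} \label{lem:support}
The support of $H^r_I(R)$ is contained in $\{\fm\}$.
\end{lemma}

\begin{proof}
We show that the module vanishes when any one variable is inverted. If we invert an entry of $u$ or $Z$, then $I$ is generated by fewer than $r$ elements, by \eqref{eq:assoc}.

Suppose we invert an entry of $Y$. Over the resulting ring there are invertible matrices $P$ and $Q$ with
\begin{displaymath}
PYQ=\begin{pmatrix} 1 & 0 \\ 0 & Y' \end{pmatrix},
\end{displaymath}
where $Y'$ has size $(m-1) \times (t-1)$. Replacing $(u,Y,Z)$ by $(uP^{-1},PYQ,Q^{-1}Z)$ does not change the ideal generated by $(uY,YZ)$. After this replacement, write $u=(u_1,u')$, let $z$ be the first row of $Z$, and let $Z'$ consist of the other rows. Up to order, the list $(uY,YZ)$ is $(u_1,z,u'Y',Y'Z')$, and so
\begin{displaymath}
[uY,YZ] \cong [u_1,z] \otimes [u'Y',Y'Z'].
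\end{displaymath}
The matrices $u'$, $Y'$, and $Z'$ have sizes $1 \times \ell$, $\ell \times (t-1)$, and $(t-1) \times \ell$, and $1 \le \ell<t-1$. Thus the second factor vanishes by Lemma~\ref{lem:vanish}.
\end{proof}

\begin{lemma} \label{lem:cohom}
Let $V \subset \bC^n$ be the zero set of $I$. Then $H^{n-r}_c(V)$ is one dimensional.
\end{lemma}

\begin{proof}
For $\epsilon \in \{0,1\}$ and $0 \le \rho \le \ell$, let $V_{\epsilon,\rho} \subset V$ be the locus where $u$ has rank $\epsilon$ and $Z$ has rank $\rho$. Recording the subspaces $\ker u$, $\ker Z$, and $\im Z$ makes $V_{\epsilon,\rho}$ a fiber bundle over a product of Grassmannians. The equations say exactly that $Y$ comes from a linear map $\bC^t/\im Z \to \ker u$, so the fiber is
\begin{displaymath}
\GL_{\epsilon}(\bC) \times \GL_{\rho}(\bC) \times \bC^{(m-\epsilon)(t-\rho)}.
\end{displaymath}
Now, $\GL_{\rho}(\bC)$ is homeomorphic to the product of the compact connected group $\mathrm{U}(\rho)$ with $\bR^{\rho^2}$. The compactly supported cohomology of the fiber therefore vanishes below degree
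\begin{displaymath}
\delta(\epsilon,\rho)=\epsilon+\rho^2+2(m-\epsilon)(t-\rho),
\end{displaymath}
and is one dimensional in that degree. Since the base is compact, connected, and simply connected, the Leray spectral sequence shows that the same holds for $V_{\epsilon,\rho}$. Using \eqref{eq:n-r}, we find
\begin{align*}
\delta(1,\rho) &= (n-r)+(\ell-\rho)^2, \\
\delta(0,\rho) &= (n-r)+(\ell-\rho)^2+2(t-\rho)-1.
\end{align*}
Thus $\delta(1,\ell)=n-r$, and $\delta(\epsilon,\rho)>n-r$ in all other cases.

The stratum $V_{1,\ell}$ is open in $V$. Its complement has a filtration by closed subsets whose successive differences are the other strata, and hence has no compactly supported cohomology in degrees $\le n-r$. It follows that $H^{n-r}_c(V) \cong H^{n-r}_c(V_{1,\ell}) \cong \bC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
By the two lemmas and Proposition~\ref{prop:top}, in the universal case we have $[uY,YZ] \cong E_R=[u,Y,Z]$. The general case follows by base change.
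\end{proof}

\begin{remark}
Lemma~\ref{lem:support} holds over any field. In positive characteristic, it combines with \eqref{eq:zhang} to show that the module in Example~\ref{ex:five} is zero. So the hypothesis on the characteristic in Theorem~\ref{thm:identity} is necessary.
\end{remark}

\section{The lower bounds} \label{s:lower}

In this section, we iterate Theorem~\ref{thm:identity} to prove the lower bounds in Theorem~\ref{thmA}, and then deduce Theorem~\ref{thmB}. All polynomial rings in this section are over $\bQ$.

\subsection{Systems}

A \emph{frame} of a polynomial ring $R$ in $n$ variables is a list of length $n$ that generates $\fm$. We call a list $f$ in $R$ \emph{punctual} if $[f] \cong E_R$, that is, if $f$ is equivalent to a frame. Our goal is to find short punctual lists of low degree in many variables. We build them by way of the following intermediate objects.

\begin{definition}
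Let $2 \le m<t$. A \emph{system with an $m \times t$ port} is a list $f$ in a polynomial ring $R$, together with a $1 \times m$ matrix $u$ and an $m \times t$ matrix $Y$ whose entries are distinct variables of $R$, with the following property: there is a list $c$ in $R$ such that $(c,u,Y)$ is a frame and
\begin{displaymath}
f \sim (c,uY).
\end{displaymath}
The \emph{length} of the system is the length of $f$. A list or system has \emph{degree $\le d$} if all its members do.
\end{definition}

For example, the list $uY$ in $\bQ[u,Y]$ is a system of length $t$ and degree $\le 2$, with $c$ empty. Adjoining a new variable to $R$, and appending it to both $f$ and $c$, increases the length of a system by one and leaves the port unchanged. We call this \emph{padding}. Punctual lists can be padded in the same way.

\begin{lemma} \label{lem:close}
Let $d \ge 2$. If there is a system of length $r$ and degree $\le d$ with a $2 \times t$ port, then there is a punctual list of length $r+2$ and degree $\le d$ in more than $t$ variables.
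\end{lemma}

\begin{proof}
Adjoin a column $z$ of $t$ new variables. By Theorem~\ref{thm:identity}, we have $(f,Yz) \sim (c,uY,Yz) \sim (c,u,Y,z)$, and the last list is a frame.
\end{proof}

\subsection{Two constructions}

Theorem~\ref{thm:identity} allows the entries of $z$ in the above proof to be arbitrary polynomials. Taking them to be the members of a second system gives our first construction.

\begin{lemma} \label{lem:compose}
Let $d \ge 3$. Suppose we are given a system of length $r$ and degree $\le d$ with a $2 \times t$ port, and a system of length at most $t$ and degree $\le d-1$ with a $2 \times t'$ port. Then there is a system of length $r+2$ and degree $\le d$ with a $2 \times t'$ port.
\end{lemma}

\begin{proof}
Write the two systems as $f \sim (c,uY)$ in $R$ and $f' \sim (c',u'Y')$ in $R'$. Pad $f'$ to length exactly $t$, and let $z$ be the column with entries $f'$. In $R \otimes_{\bQ} R'$, the two entries of $Yz$ have degree $\le d$, and Theorem~\ref{thm:identity} gives
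\begin{displaymath}
(f,Yz) \sim (c,uY,Yz) \sim (c,u,Y,f') \sim (c,u,Y,c',u'Y').
\end{displaymath}
Since $(c,u,Y,c',u',Y')$ is a frame, $(f,Yz)$ is a system with port $(u',Y')$.
\end{proof}

The second construction doubles the size of a port using a bounded number of quadrics. It uses the case $m=3$ of the identity, in which $Z$ has twice as many entries as $uY$. Direct substitution would produce cubics, but these are built from a bounded number of quadrics, for which we introduce new variables.

\begin{lemma} \label{lem:double}
Suppose we are given a system of length $r$ and degree $\le 2$ with a $3 \times t$ port, and let $m' \in \{2,3\}$. Then there is a system of length $r+6m'+6$ and degree $\le 2$ with an $m' \times 2t$ port.
\end{lemma}

\begin{proof}
Write the given system as $f \sim (c,uY)$, and let $y_1$, $y_2$, $y_3$ be the rows of $Y$. Adjoin a $1 \times m'$ matrix $u'$ and an $m' \times 2t$ matrix $Y'$ of new variables. Cut the $j$th row of $Y'$ into two halves, and regard these as columns $y'_{j1}$ and $y'_{j2}$ of length $t$. Let $Z$ be the $t \times 2$ matrix whose $l$th column is $\sum_j u'_j y'_{jl}$. The entries of $Z$ are then the entries of $u'Y'$, and
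\begin{displaymath}
(YZ)_{il}=\sum_{j=1}^{m'} u'_j \,(y_i\, y'_{jl}).
\end{displaymath}
Now adjoin variables $w_{ijl}$ for $1 \le i \le 3$, $1 \le j \le m'$, and $1 \le l \le 2$, and consider the lists
\begin{displaymath}
a=\bigl(w_{ijl}-y_i\,y'_{jl}\bigr)_{i,j,l}, \qquad b=\Bigl(\sum_{j} u'_j w_{ijl}\Bigr)_{i,l}.
\end{displaymath}
They have degree $\le 2$, and their lengths are $6m'$ and $6$. The lists $(a,b)$ and $(a,YZ)$ have the same length and generate the same ideal. By Theorem~\ref{thm:identity}, we thus have
\begin{displaymath}
(f,a,b) \sim (c,a,uY,YZ) \sim (c,a,u,Y,Z) \sim (c,a,u,Y,u'Y').
\end{displaymath}
Finally, $(c,a,u,Y,u',Y')$ is a frame. Indeed, its length is the number of variables, its members lie in $\fm$, the ideal generated by $(c,u,Y,u',Y')$ contains every variable other than the $w_{ijl}$, and modulo this ideal $a$ is the list of the $w_{ijl}$.
\end{proof}

\subsection{The iteration}

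We now combine the two constructions.

\begin{proposition} \label{prop:systems}
The following systems exist.
\begin{enumerate}
\item For $j \ge 0$, a system of length $60+24j$ and degree $\le 2$ with a $2 \times t$ port, where $t=84 \cdot 2^j$.
\item For $d \ge 3$ and $j \ge 1$, a system of length $82+2j$ and degree $\le d$ with a $2 \times t$ port, where $t \ge 84\,A_{d-1}(j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Start from the system $uY$ with a $3 \times 42$ port, which has length~42. Apply Lemma~\ref{lem:double} $j$ times with $m'=3$, and then once with $m'=2$. The resulting length is $42+24j+18$.

(b) For $d \ge 2$, consider the following statement:
\begin{itemize}
\item[$(\ast_d)$] For every $i \ge 1$ there is a system of length at most $84i$ and degree $\le d$ with a $2 \times t$ port, where $t \ge 84\,A_{d-1}(i)$.
\end{itemize}
Since $60+24i$ and $82+2i$ are both at most $84i$, part~(a) implies $(\ast_2)$, and part~(b) for a given $d$ implies $(\ast_d)$. By induction on $d$, we may therefore assume $(\ast_{d-1})$ when proving (b) for $d$.

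We proceed by induction on $j$. For $j=1$, use the system from (a) with $j=1$; it has length~84, and $t=168=84\,A_{d-1}(1)$. Suppose we have the required system for $j$, and put $i=A_{d-1}(j)$, so that $t \ge 84i$. By $(\ast_{d-1})$, there is a system of length at most $t$ and degree $\le d-1$ with a $2 \times t'$ port, where
\begin{displaymath}
t' \ge 84\,A_{d-2}(i)=84\,A_{d-1}(j+1).
\end{displaymath}
Lemma~\ref{lem:compose} now yields the required system for $j+1$.
\end{proof}

\begin{theorem} \label{thm:lower}
The following punctual lists exist.
\begin{enumerate}
\item For $r \ge 62$, one of length $r$ and degree $\le 2$ in at least $2^{r/24}$ variables.
\item For $d \ge 3$ and $r \ge 86$, one of length $r$ and degree $\le d$ in at least $A_{d-1}(\lfloor r/2 \rfloor-42)$ variables.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:close} to the systems of Proposition~\ref{prop:systems}, and pad the result to length $r$. In (a), take $j=\lfloor (r-62)/24 \rfloor$; then $j>r/24-4$, and so $84 \cdot 2^j \ge 2^{r/24}$. In (b), take $j=\lfloor r/2 \rfloor-42$.
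\end{proof}

\subsection{Three generators}

So far we have substituted polynomials for the matrix $Z$ in Theorem~\ref{thm:identity}. Substituting them for $Y$ instead shortens a punctual list.

\begin{lemma} \label{lem:shorten}
Let $t \ge 3$. If there is a punctual list of length at most $2t$ and degree $\le d$ in $n \ge 1$ variables, then there is one of length $t+2$ and degree $\le d+1$ in more than $n$ variables.
\end{lemma}

\begin{proof}
Pad the list to length $2t$ and arrange it as a $2 \times t$ matrix $Y$. Then $Y \sim x$, where $x$ is the list of variables. Adjoin a row $u$ of two new variables and a column $z$ of $t$ new variables. By Theorem~\ref{thm:identity}, we have $(uY,Yz) \sim (u,Y,z) \sim (u,x,z)$, and the last list is a frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Theorem~\ref{thm:lower}(b) gives a punctual list of length~90 and degree $\le e+1$ in at least $A_e(3)$ variables. Six applications of Lemma~\ref{lem:shorten} give punctual lists of lengths $47$, $26$, $15$, $10$, $7$, and $6$. The last of these has degree $\le e+7$. Arrange it as a $2 \times 3$ matrix. By Example~\ref{ex:minors}, the three $2 \times 2$ minors form a punctual list, and they have degree $\le 2e+14$.
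\end{proof}

\section{The upper bounds} \label{s:upper}

In this section, we prove Theorem~\ref{thmC}, and use it to complete the proof of Theorem~\ref{thmA}.

\subsection{One extra generator}

Let $T \subset R$ be as in Theorem~\ref{thmC}, and put $s=\dim T$. For any $T$-module $M$, finitely generated or not, flatness gives
\begin{equation} \label{eq:ass}
\Ass_R(M \otimes_T R)=\bigcup_{\fp \in \Ass_T M} \Ass_R(R/\fp R)=\{\fp R \mid \fp \in \Ass_T M\};
\end{equation}
see \cite[Theorem~23.2]{Mat}. We need two further properties of modules extended from $T$.

\begin{lemma} \label{lem:depth}
Let $M$ be a $T$-module and let $\fq$ be a prime of $R$. Then $H^a_{\fq}(M \otimes_T R_{\fq})=0$ for $a<\hgt \fq-s$.
\end{lemma}

\begin{proof}
Let $\fp=\fq \cap T$ and $c=\hgt \fq-s$; we may assume $c>0$. The fiber ring $R_{\fq}/\fp R_{\fq}$ is Cohen--Macaulay of dimension $\hgt \fq-\hgt \fp \ge c$ \cite[\S 23]{Mat}. Choose $y_1,\ldots,y_c \in \fq$ forming a regular sequence on it. By \cite[Corollary to Theorem~22.5]{Mat}, they form a regular sequence on $R_{\fq}$, and each $R_{\fq}/(y_1,\ldots,y_j)$ is flat over $T$. Hence $y_j$ acts injectively on $M \otimes_T R_{\fq}/(y_1,\ldots,y_{j-1})$ for every $j$. The vanishing now follows by the usual induction on the length of the sequence.
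\end{proof}

\begin{lemma} \label{lem:torsion}
Let $M$ be a $T$-module and let $f \in R$. Then there is a submodule $M' \subset M$ such that each element of $M' \otimes_T R$ is killed by a power of $f$, and $f$ acts injectively on $(M/M') \otimes_T R$.
\end{lemma}

\begin{proof}
Let $M'$ consist of the elements $x \in M$ such that $x \otimes 1$ is killed by a power of $f$. This is a submodule with the first property. Suppose the second property fails. By \eqref{eq:ass}, there is $x \in M \setminus M'$ whose image in $M/M'$ has a prime annihilator $\fp$ with $f \in \fp R$. Since $\fp x \subset M'$, the element $f \cdot (x \otimes 1)$ lies in $M' \otimes_T R$, and so is killed by a power of $f$. Thus $x \in M'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\fq$ be a prime of $R$ of height at least $s+2$. We have $H^j_{JR}(R)=H^j_J(T) \otimes_T R$ for all $j$. By \eqref{eq:ses}, it is therefore enough to show that $\fq$ is associated to neither $H^0_{(f)}(M \otimes_T R)$ nor $H^1_{(f)}(M \otimes_T R)$, for any $T$-module $M$. Both modules are supported on the zero set of $f$, so we may assume $f \in \fq$.

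The first module is contained in $M \otimes_T R$, and Lemma~\ref{lem:depth} with $a=0$ applies. For the second, take $M'$ as in Lemma~\ref{lem:torsion} and put $N=(M/M') \otimes_T R$. There is an exact sequence
\begin{displaymath}
0 \to N \to N_f \to H^1_{(f)}(M \otimes_T R) \to 0.
\end{displaymath}
Localize it at $\fq$. Since $f \in \fq$ acts invertibly on the middle term, that term has no local cohomology with support in $\fq$. Thus
\begin{displaymath}
H^0_{\fq}\bigl(H^1_{(f)}(M \otimes_T R)_{\fq}\bigr) \cong H^1_{\fq}(N_{\fq}),
\end{displaymath}
which vanishes by Lemma~\ref{lem:depth} with $a=1$.
\end{proof}

\subsection{Strong subspaces}

We next explain how to produce subrings $T$ as above. The results in this subsection are essentially those of \cite{AH1} and \cite{KLP}; we give the proofs because we need explicit constants. We begin with a reduction.

\begin{lemma} \label{lem:homog}
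In the definition of $h(r,d)$, one may assume that $k$ is algebraically closed and that $I$ is generated by $r$ forms of degree exactly $d$.
\end{lemma}

\begin{proof}
If $\fp$ is associated to $H^i_I(R)$ then, after extending scalars to $\overline{k}$, any minimal prime of the extension of $\fp$ is associated to the extended module, and has the same height as $\fp$. Next, adjoin a variable $x_0$ and replace each generator $f_j$ by $x_0^d f_j(x_1/x_0,\ldots,x_n/x_0)$. After inverting $x_0$ and rescaling the other variables, the new ideal becomes $IR[x_0^{\pm 1}]$. The prime $\fp R[x_0^{\pm 1}]$ is associated to its $i$th local cohomology module, and so the homogenized ideal also gives an associated prime of height $\hgt \fp$.
\end{proof}

For the rest of \S\ref{s:upper}, let $R=k[x_1,\ldots,x_n]$ with $k$ algebraically closed of characteristic~0. For $F \in R$, let $\Crit(F) \subset \bA^n$ be the common zero set of the partial derivatives of $F$. The empty set has infinite codimension. By a \emph{graded subspace} we mean the span of finitely many forms of positive degree.

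\begin{definition}
Let $\sigma$ be a positive integer. A non-zero form $F$ of positive degree is \emph{$\sigma$-weak} if $\codim \Crit(F) \le 2\sigma$. A graded subspace is \emph{$\sigma$-strong} if it contains no $\sigma$-weak form.
\end{definition}

Linear forms are never weak. The next lemma follows from \cite[Theorem~1.4]{KLP}.

\begin{lemma} \label{lem:weak}
A $\sigma$-weak form $F$ of degree $e$ lies in a subalgebra generated by at most $4(e-1)\sigma$ forms of positive degree less than $e$.
\end{lemma}

\begin{proof}
Let $X$ be an irreducible component of $\Crit(F)$ of codimension $c \le 2\sigma$, and let $p$ be a smooth point of $X$. Near $p$, the ideal of $X$ is generated by functions $\gamma_1,\ldots,\gamma_c$ with independent differentials at $p$. By Euler's formula $F$ vanishes on $X$, so $F=\sum_i \gamma_i \eta_i$ near $p$. Since $dF$ vanishes at $p$, so does each $\eta_i$. Let $\gamma_{i,j}$ and $\eta_{i,j}$ be the degree $j$ parts of the power series $\gamma_i(p+x)$ and $\eta_i(p+x)$. The degree $e$ part of $F(p+x)$ is $F(x)$, and so
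\begin{displaymath}
F=\sum_{i=1}^c \sum_{j=1}^{e-1} \gamma_{i,j}\,\eta_{i,e-j}. \qedhere
\end{displaymath}
\end{proof}

\begin{lemma} \label{lem:strong}
Let $G$ be a $\sigma$-strong graded subspace of dimension $s \le \sigma$. Then $T=k[G]$ is a polynomial ring of dimension $s$, the ring $R$ is flat over $T$, and every prime of $T$ extends to a prime of $R$.
\end{lemma}

\begin{proof}
We may assume $s \ge 1$. Let $g_1,\ldots,g_s$ be a homogeneous basis of $G$. Let $F$ be any non-zero element of $G$, and let $F' \in G$ be its homogeneous component of top degree. Each non-zero partial derivative of $F'$ is the leading form of the corresponding derivative of $F$, so $\codim \Crit(F) \ge \codim \Crit(F') \ge 2\sigma+1$. The locus $\Sigma$ where $dg_1,\ldots,dg_s$ are linearly dependent is the union of the sets $\Crit(F)$, which form an algebraic family over $\bP^{s-1}$. Hence $\codim \Sigma \ge (2\sigma+1)-(s-1) \ge s+2$.

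Let $X=\Spec R/(g_1,\ldots,g_s)$. Every component of $X$ has codimension at most $s$, and $X$ is smooth of codimension $s$ away from $\Sigma$. So $X$ is a complete intersection that is regular in codimension one, and is therefore normal. Being a cone, it is connected, and thus integral. As the $g_i$ form a homogeneous regular sequence, they are algebraically independent and $R$ is free over $T$. Moreover, for $a \in k^s$ the degree filtration on $R/(g_1-a_1,\ldots,g_s-a_s)$ has associated graded ring $R/(g_1,\ldots,g_s)$. Thus every closed fiber of $\Spec R \to \Spec T$ is integral.

The set of points with geometrically integral fiber is constructible \cite[Th\'eor\`eme~9.7.7]{EGA}, so all fibers are integral. For a prime $\fp$ of $T$, flatness shows that $R/\fp R$ embeds in the coordinate ring of the fiber over $\fp$. It is therefore a domain.
\end{proof}

\subsection{Removing weak forms}

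Following \cite{AH1}, we reach a strong subspace by repeatedly replacing weak forms with forms of lower degree. To track the cost, define functions on the positive integers by
\begin{displaymath}
\beta_1(x)=x, \qquad \Phi_e(x)=8e\,\beta_{e-1}(x), \qquad \beta_e(x)=\Phi_e^{x+1}(x) \qquad (e \ge 2).
\end{displaymath}
All of these functions are non-decreasing, and their values at $x$ are at least $x$. In the next lemma, the integer $\rho$ reserves room for forms of higher degree.

\begin{lemma} \label{lem:regularize}
Let $G$ be a graded subspace in degrees $\le e$, and let $\rho \ge 0$ and $\sigma \ge 1$ be integers with $\dim G+\rho \le \sigma$. Then there is a graded subspace $G'$ in degrees $\le e$ and a positive integer $\sigma' \le \beta_e(\sigma)$ such that $G \subset k[G']$, $\dim G'+\rho \le \sigma'$, and $G'$ is $\sigma'$-strong.
\end{lemma}

\begin{proof}
For $e=1$, take $G'=G$ and $\sigma'=\sigma$. Let $e \ge 2$, and assume the lemma for $e-1$. We work with triples $(L,W,\tau)$, where $L$ is a graded subspace in degrees $<e$, the space $W$ consists of forms of degree $e$, and
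\begin{displaymath}
G \subset k[L \oplus W], \qquad \dim L+\dim W+\rho \le \tau.
\end{displaymath}
Initially $L \oplus W=G$ and $\tau=\sigma$.

Given a triple, apply the inductive hypothesis to $L$, with $\rho+\dim W$ and $\tau$ in place of $\rho$ and $\sigma$. We obtain a $\tau'$-strong subspace $L'$, with $\tau' \le \beta_{e-1}(\tau)$. If $W$ is $\tau'$-strong, we stop and take $G'=L' \oplus W$ and $\sigma'=\tau'$. Otherwise, choose a $\tau'$-weak form $F \in W$, add to $L'$ the forms provided by Lemma~\ref{lem:weak}, and replace $W$ by a complement of $kF$. Since $\tau'+4(e-1)\tau' \le \Phi_e(\tau)$, we obtain a new triple with last entry $\Phi_e(\tau)$.

Each new triple has a smaller $W$, so we stop after at most $\sigma$ replacements. Thus $\sigma' \le \beta_{e-1}(\Phi_e^{\sigma}(\sigma)) \le \beta_e(\sigma)$.
\end{proof}

In the top degree, Theorem~\ref{thmC} lets us ignore one weak form. We therefore need to act only when there are two, and can then remove both at once.

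\begin{proposition} \label{prop:upper}
For $d \ge 2$ and $r \ge 1$, we have $h(r,d) \le \Phi_d^{\lfloor r/2 \rfloor+1}(r)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:homog}, we may assume that $I$ is generated by a space $W_0$ of forms of degree $d$, with $\dim W_0 \le r$. We work with triples $(L,W,\tau)$, where $L$ is a graded subspace in degrees $<d$, the space $W$ is contained in $W_0$, and
\begin{displaymath}
W_0=(W_0 \cap k[L])+W, \qquad \dim L+\dim W \le \tau.
\end{displaymath}
The initial triple is $(0,W_0,r)$. Given a triple, apply Lemma~\ref{lem:regularize} to $L$, with $\rho=\dim W$. We obtain a $\tau'$-strong subspace $L'$ in degrees $<d$ with $L \subset k[L']$ and $\dim L'+\dim W \le \tau' \le \beta_{d-1}(\tau)$. There are two cases.

First, suppose $W$ contains two linearly independent $\tau'$-weak forms. Add to $L'$ the forms that Lemma~\ref{lem:weak} provides for each of them, and replace $W$ by a complement of their span. Since $\tau'+8(d-1)\tau' \le \Phi_d(\tau)$, we obtain a new triple with last entry $\Phi_d(\tau)$, and we repeat the procedure. As $\dim W$ drops by two, this case occurs at most $\lfloor r/2 \rfloor$ times.

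We therefore reach the second case, in which all $\tau'$-weak forms in $W$ are proportional, with $\tau \le \Phi_d^{\lfloor r/2 \rfloor}(r)$. Let $f$ be one of these forms, or let $f=0$ if there are none, and write $W=W' \oplus kf$. Then $L' \oplus W'$ is $\tau'$-strong of dimension at most $\tau'$. By Lemma~\ref{lem:strong}, the ring $T=k[L' \oplus W']$ satisfies the hypotheses of Theorem~\ref{thmC}. The ideal $I$ is generated by $f$ and $W_0 \cap T$. Hence every associated prime of $H^i_I(R)$ has height at most $\tau'+1 \le \Phi_d(\tau) \le \Phi_d^{\lfloor r/2 \rfloor+1}(r)$.
\end{proof}

\subsection{Proof of the main theorem}

It remains to estimate the functions $\Phi_e$.

\begin{lemma} \label{lem:phi}
For $e \ge 3$ and $x \ge 1$, we have $\Phi_e(x) \le A_{e-2}(5ex)$.
\end{lemma}

\begin{proof}
We have $\Phi_2(x)=16x$, so $\Phi_3(x)=24x \cdot 16^{x+1} \le 2^{5x+9} \le A_1(15x)$. Suppose the bound holds for some $e \ge 3$. Since $\log^*(10ex) \le x+e+4$, Lemma~\ref{lem:iterate} gives
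\begin{displaymath}
\beta_e(x) \le A_{e-1}\bigl(x+1+\log^*(10ex)\bigr) \le A_{e-1}(2x+e+5).
\end{displaymath}
Using $8(e+1) \le 2^{e+3}$ and \eqref{eq:ack}, we conclude that
\begin{displaymath}
\Phi_{e+1}(x) \le A_{e-1}(2x+2e+8) \le A_{e-1}\bigl(5(e+1)x\bigr). \qedhere
\end{displaymath}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $I$ is generated by a punctual list of length $r$ in $n$ variables, then $\fm$ is an associated prime of $H^r_I(R)$ of height $n$. The lower bounds thus follow from Theorem~\ref{thm:lower}. For $d=2$, Proposition~\ref{prop:upper} gives $h(r,2) \le 16^{\lfloor r/2 \rfloor+1}r \le 16r \cdot 4^r$. For $d \ge 3$, the same proposition and Lemmas~\ref{lem:phi} and~\ref{lem:iterate} give
\begin{displaymath}
h(r,d) \le \Phi_d^{\lfloor r/2 \rfloor+1}(r) \le A_{d-1}\bigl(\lfloor r/2 \rfloor+1+\log^*(10dr)\bigr). \qedhere
\end{displaymath}
\end{proof}

\begin{thebibliography}{BMN+}

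\bibitem[AH1]{AH1} T.~Ananyan, M.~Hochster. Small subalgebras of polynomial rings and Stillman's conjecture. \emph{J. Amer. Math. Soc.} \textbf{33} (2020), 291--309. arXiv:1610.09268

\bibitem[AH2]{AH2} T.~Ananyan, M.~Hochster. Strength conditions, small subalgebras, and Stillman bounds in degree $\le 4$. \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020), 4757--4806. arXiv:1810.00413

\bibitem[BMN+]{BMN} J.~Beder, J.~McCullough, L.~N\'u\~nez-Betancourt, A.~Seceleanu, B.~Snapp, B.~Stone. Ideals with larger projective dimension and regularity. \emph{J. Symbolic Comput.} \textbf{46} (2011), 1105--1113. arXiv:1101.3368

\bibitem[BS]{BS} W.~Bruns, R.~Schw\"anzl. The number of equations defining a determinantal variety. \emph{Bull. London Math. Soc.} \textbf{22} (1990), 439--445.

\bibitem[CLM]{CLM} G.~Caviglia, Y.~Liang, C.~Meng. Explicit Stillman bounds for all degrees. arXiv:2507.19617

\bibitem[EGA]{EGA} A.~Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie. \emph{Publ. Math. IH\'ES} \textbf{28} (1966).

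\bibitem[Gro]{Gro} A.~Grothendieck. On the de Rham cohomology of algebraic varieties. \emph{Publ. Math. IH\'ES} \textbf{29} (1966), 95--103.

\bibitem[HKM]{HKM} C.~Huneke, D.~Katz, T.~Marley. On the support of local cohomology. \emph{J. Algebra} \textbf{322} (2009), 3194--3211.

\bibitem[ILL+]{ILL} S.~B.~Iyengar, G.~J.~Leuschke, A.~Leykin, C.~Miller, E.~Miller, A.~K.~Singh, U.~Walther. \emph{Twenty-four hours of local cohomology}. Graduate Studies in Mathematics 87, American Mathematical Society, 2007.

\bibitem[JPSW]{JPSW} J.~Jeffries, V.~Pandey, A.~K.~Singh, U.~Walther. The arithmetic rank of determinantal nullcones. arXiv:2509.20470

\bibitem[KLP]{KLP} D.~Kazhdan, A.~Lampert, A.~Polishchuk. Schmidt rank and singularities. arXiv:2104.10198

\bibitem[Lyu]{Lyu} G.~Lyubeznik. Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra). \emph{Invent. Math.} \textbf{113} (1993), 41--55.

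\bibitem[LSW]{LSW} G.~Lyubeznik, A.~K.~Singh, U.~Walther. Local cohomology modules supported at determinantal ideals. \emph{J. Eur. Math. Soc.} \textbf{18} (2016), 2545--2578. arXiv:1308.4182

\bibitem[Mat]{Mat} H.~Matsumura. \emph{Commutative ring theory}. Cambridge Studies in Advanced Mathematics 8, Cambridge University Press, 1986.

\bibitem[McC]{McC} J.~McCullough. A family of ideals with few generators in low degree and large projective dimension. \emph{Proc. Amer. Math. Soc.} \textbf{139} (2011), 2017--2023. arXiv:1005.3361

\bibitem[Wal]{Wal} U.~Walther. Algorithmic computation of local cohomology modules and the local cohomological dimension of algebraic varieties. \emph{J. Pure Appl. Algebra} \textbf{139} (1999), 303--321.

\bibitem[Zha]{Zha} Y.~Zhang. A property of local cohomology modules of polynomial rings. \emph{Proc. Amer. Math. Soc.} \textbf{139} (2011), 125--128. arXiv:1001.3363

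\end{thebibliography}

\end{document}
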